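\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bochner--Riesz means on projective spaces and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of $p$ for which Bochner--Riesz means of every positive order are bounded on $L^p$ of a complex or quaternionic projective space. It is the Euclidean range in the dimension of the Hopf sphere, rather than in the dimension of the space. For sufficiency we straighten the geodesics after adding variables and apply the recent Euclidean local smoothing theorem. Necessity comes from a curvature obstruction valid on every closed manifold. As applications we obtain sharp ranges for spectral projections, local smoothing and the Nikodym maximal function, and a gap theorem for constant curvature.
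\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and put $P=\sqrt{-\Delta_g}$. For $\delta\geq0$ and $\lambda>0$, the Bochner--Riesz means are the operators
\[
S^\delta_\lambda:=(1-\lambda^{-2}P^2)_+^\delta .
\]
For $1\le p<\infty$, they converge to the identity on $L^p(M)$ exactly when
\begin{equation}\label{BR}
\sup_{\lambda>0}\|S^\delta_\lambda\|_{L^p(M)\to L^p(M)}<\infty .
\end{equation}
Write
\[
\alpha(p):=\Big|\frac1p-\frac12\Big|,\qquad \delta(p):=\max\Big\{n\alpha(p)-\frac12,\,0\Big\}.
\]
The bound \eqref{BR} implies its Euclidean counterpart \cite{KST}, so it forces $\delta\geq\delta(p)$. In the other direction Sogge proved the following.

\begin{theorem}[\cite{So87}]\label{sogge}
If $\alpha(p)\geq\frac1{n+1}$ and $\delta>\delta(p)$, then \eqref{BR} holds.
\end{theorem}

The Bochner--Riesz conjecture on $M$ asserts that the restriction on $p$ can be dropped. Its central case concerns arbitrarily small orders, so we define
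\[
\alpha_*(M):=\sup\{\alpha(p):\ \eqref{BR}\text{ holds for every }\delta>0\}.
\]
Then $\alpha_*(M)\le\frac1{2n}$, and the conjecture predicts equality. Equality holds on $S^2$ \cite{So86}. Theorem \ref{sogge} does not even give $\alpha_*(M)>0$.

The classical test cases are spheres and projective spaces, whose eigenfunction expansions were studied by Bonami and Clerc \cite{BC}. Their geodesic flows are periodic, so the problem is governed by local oscillatory integral operators. Guth, Hickman and Iliopoulou \cite{GHI} proved the sharp universal bounds for such operators. They pointed out the consequences for spheres and suggested treating other manifolds with periodic flow. For $n\geq3$ the universal bounds do not reach $\delta=0^+$ at any $p\neq2$, because geodesics can be compressed into small sets, as Minicozzi and Sogge \cite{MS} showed.

Gao, Li and Wang \cite{GLW} excluded this compression by requiring the tubes to be straight. Their key observation is that straightness is needed only after a change of the spatial variables, and that a projective change achieves it for Euclidean Bochner--Riesz operators. Guo, Wang and Zhang \cite{GWZ} placed this within the framework of Bourgain's condition. Dai, Gong, Guo and Zhang then identified the manifolds to which the framework applies.

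\begin{theorem}[\cite{DGGZ}]\label{dggz}
Let $n\geq3$. The distance function of $M$ satisfies Bourgain's condition if and only if $M$ has constant sectional curvature. If $M$ is analytic and its curvature is not constant, the Euclidean bound for the reduced Carleson--Sj\"olin operator fails for some $p>\frac{2n}{n-1}$.
\end{theorem}

See \cite{DGG,GGNSZ} for further developments. On complex and quaternionic projective spaces the Euclidean prediction is therefore the wrong one, and the problem is to find what replaces it. In the straight case, the local smoothing conjecture has recently been proved.

\begin{theorem}[\cite{OAI}; see also \cite{Te,Wa}]\label{LS}
Let $N\geq2$ and $2\le p\le\frac{2N}{N-1}$. For every $\eps>0$,
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^N\times[1,2])}\lesssim_\eps\|f\|_{L^p_\eps(\R^N)}.
\]
\end{theorem}

By a \emph{projective space} we shall mean $\CP^m$ or $\HP^m$ with $m\geq2$, carrying the symmetric metric with curvature between $1$ and $4$. To it we attach the number
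\begin{equation}\label{N}
N:=\begin{cases} 2m+1=n+1, & M=\CP^m,\\ 4m+3=n+3, & M=\HP^m.\end{cases}
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a projective space and $1\le p\le\infty$. Then \eqref{BR} holds for every $\delta>0$ if and only if
\[
\Big|\frac1p-\frac12\Big|\le\frac1{2N}.
\]
In particular, $\alpha_*(\CP^m)=\frac1{4m+2}$ and $\alpha_*(\HP^m)=\frac1{8m+6}$.
\end{theorem}

For example, the range on $\CP^2$ is $\frac53\le p\le\frac52$, while the conjecture predicts $\frac85\le p\le\frac83$. To our knowledge, no manifold of nonconstant curvature and dimension at least three was known to have $\alpha_*(M)>0$.

The necessity in Theorem \ref{main} is a case of a general obstruction. For a unit tangent vector $v$, let $R_v=R(\cdot,v)v$ be the Jacobi operator on $v^\perp$.

\begin{definition}
Let $\kappa(M)$ be the largest dimension of a subspace $E\subset v^\perp$ with $\dim(E+R_vE)=2\dim E$, where $v$ ranges over all unit tangent vectors.
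\end{definition}

\begin{theorem}\label{nec}
Let $M$ be any closed manifold and $1\le p\le\infty$. If \eqref{BR} holds, then
\[
\delta\geq\frac1{12}\Big((n+\kappa(M))\,\alpha(p)-\frac12\Big).
\]
Consequently $\alpha_*(M)\le\frac1{2(n+\kappa(M))}$.
\end{theorem}

The proof of Theorem \ref{main} has a parallel in the observation of \cite{GLW}. By Beltrami's theorem, no change of variables straightens the geodesics of a projective space. They can, however, be straightened once $N-n$ variables have been added. We lift to $S^N$ by the Hopf map, and then apply a projective change of variables in space-time. Both maps are classical, and one would expect the added variables to cause a loss. The new point is that they do not. We show that each of them corresponds to one extra order of vanishing in a determinant of Jacobi fields.

The link between such vanishing and the failure of $L^p$ bounds goes back to Bourgain \cite{Bo} and to \cite{GWZ,DGGZ}. The passage from tubes to multipliers is Fefferman's \cite{Fe}, in the form used on manifolds in \cite{MS}. Lifts of curved Kakeya configurations to straight ones in higher dimensions also occur, as we recall, in recent work of Nadjimzadah.

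\begin{remark}
Theorem \ref{LS} is at present a preprint. We use it as a black box, and only for the sufficiency statements. Theorem \ref{nec} and all the necessity statements are independent of it. We do not determine the critical order $\delta$ for all $p$ with $\alpha(p)>\frac1{2N}$, and we do not claim that the factor $\frac1{12}$ is sharp. For the Cayley plane, Theorem \ref{nec} gives $\alpha_*\le\frac1{46}$. There is no Hopf map in that case, and we have no matching lower bound.
\end{remark}

Section \ref{app} contains the applications. Section \ref{red} collects some reductions. In Section \ref{str} we straighten the geodesics and prove the sufficiency in Theorem \ref{main}. In Section \ref{comp} we construct a compressed family of geodesic tubes. Theorem \ref{nec} and the necessity in Theorem \ref{main} are proved in Section \ref{fin}.

\medskip
{\bf Notations.} We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the manifold, the exponents, $\eps$ and fixed cutoff functions. We write $X\sim Y$ if $X\lesssim Y\lesssim X$. The Sobolev norm is $\|f\|_{L^p_s}=\|(1-\Delta)^{s/2}f\|_p$. For $\lambda\geq1$ we set
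\[
\|f\|_{p,\lambda}:=\|f\|_p+\lambda^{-1}\|\nabla f\|_p .
\]
On the line, $\widehat\chi(t)=\int e^{-it\mu}\chi(\mu)\,d\mu$. The indicator function of a set $E$ is $1_E$.

\section{Applications}\label{app}

In the first three subsections $M$ is a projective space and $N$ is given by \eqref{N}. We use the results of the later sections freely. In particular, $n+\kappa(M)\geq N$ by Lemma \ref{kappa}.

\subsection{Spectral projections}
Let $\lambda_0<\lambda_1<\cdots$ be the distinct eigenvalues of $P$, and let $H_k$ be the orthogonal projections onto the eigenspaces.

\begin{corollary}
Let $1<p<\infty$. The bound $\|H_k\|_{L^p\to L^p}\lesssim_\eps(1+\lambda_k)^\eps$ holds for every $\eps>0$ if and only if $\alpha(p)\le\frac1{2N}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lift} the $\lambda_k$ are $1$-separated. Hence $H_k=\chi(P-\lambda_k)$ for a fixed $\chi\in C_c^\infty(\R)$, and sufficiency follows from Theorem \ref{main} and Lemma \ref{sub}.

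Conversely, $\chi(P-\lambda)=\sum_k\chi(\lambda_k-\lambda)H_k$. So the stated bound gives $\|\chi(P-\lambda)\|_{L^p\to L^p}\lesssim\lambda^\eps$ for every Schwartz function $\chi$. Proposition \ref{lower} then forces $\alpha(p)\le\frac1{2N}$.
\end{proof}

\subsection{Local smoothing estimates for the wave equation}

\begin{corollary}
Let $2\le p<\infty$. The estimate
\begin{equation}\label{LSM}
\|e^{itP}f\|_{L^p(M\times[0,1])}\lesssim_\eps\|f\|_{L^p_\eps(M)}
\end{equation}
holds for every $\eps>0$ if and only if $p\le\frac{2N}{N-1}$.
\end{corollary}

\begin{proof}
Let $p\le\frac{2N}{N-1}$. By Lemma \ref{lift} we may work on $S^N$. Let $A$ be the operator \eqref{A}, and let $F_\lambda$ be a Littlewood--Paley piece of $F$ at frequency $\lambda\geq1$. Its $A$-spectrum lies in $[\lambda/2,C\lambda]$. Choose $\phi$ with $\widehat\phi\in C_c^\infty((0,\infty))$ and $\widehat\phi=1$ on $[1/2,C]$. Then
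\[
e^{itA}F_\lambda=2\int\lambda\phi(\lambda s)\cos((t-s)A)F_\lambda\,ds .
\]
The function $\cos(tA)F_\lambda$ is $2\pi$-periodic in $t$. Minkowski's inequality, Proposition \ref{wave} and \eqref{LP} give
\[
\|e^{itA}F_\lambda\|_{L^p(S^N\times[0,1])}\lesssim\lambda^{\eps/2}\|F_\lambda\|_{p,\lambda}\lesssim\lambda^{-\eps/2}\|F\|_{L^p_\eps}.
\]
Summing over dyadic $\lambda$ proves \eqref{LSM} with $A$ in place of $P$. The difference $P-A$ is a pseudodifferential operator of order $-1$, so it is bounded on $L^p_\eps$. The expansion $e^{itP}=\sum_{l\geq0}\frac{(it)^l}{l!}e^{itA}(P-A)^l$ now gives \eqref{LSM}.

Conversely, assume \eqref{LSM}, and let $\chi$ be the function in Proposition \ref{lower}. Since $\widehat\chi$ is supported in $(0,1)$, the formula
\[
\chi(P-\lambda)=\frac1{2\pi}\int\widehat\chi(t)e^{-it\lambda}e^{itP}\,dt
\]
gives $\|\chi(P-\lambda)f\|_p\lesssim\|f\|_{L^p_\eps}$. Apply this to $\beta(\lambda^{-2}P^2)f$, where $\beta\in C_c^\infty(\R)$ equals $1$ on $[0,4]$. The remaining part of $f$ contributes $O(\|f\|_p)$, by the rapid decay of $\chi$ and Sobolev embedding. By \eqref{LP} we obtain $\|\chi(P-\lambda)\|_{L^p\to L^p}\lesssim\lambda^\eps$, and Proposition \ref{lower} applies.
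\end{proof}

\subsection{The Nikodym maximal function}
Fix a small $r_0>0$. For $0<\eta\ll1$ put
\[
f^*_\eta(x):=\sup_\gamma\eta^{1-n}\int_{\gamma^\eta}|f|,
\]
where $\gamma$ ranges over the geodesic segments of length $r_0$ centered at $x$, and $\gamma^\eta$ is the $\eta$-neighborhood of $\gamma$.

\begin{corollary}
Let $1\le q<\infty$. The bound $\|f^*_\eta\|_{L^q(M)}\lesssim_\eps\eta^{-\eps}\|f\|_{L^q(M)}$ holds for every $\eps>0$ if and only if $q\geq N$.
\end{corollary}

\begin{proof}
Let $\pi:S^N\to M$ be the Hopf map and $z\in\pi^{-1}(x)$. The horizontal lift $\widetilde\gamma$ of $\gamma$ through $z$ is an arc of a great circle. Every fiber over $\gamma^\eta$ passes within $\eta$ of $\widetilde\gamma$, so it meets $\widetilde\gamma^{2\eta}$ in a set of measure $\gtrsim\eta^{N-n}$. The coarea formula gives
\[
f^*_\eta\circ\pi\lesssim(f\circ\pi)^*_{2\eta},
\]
where the right side is the maximal function of $S^N$. On a small cap, the central projection $(z_0,z')\mapsto z'/z_0$ is bi-Lipschitz and sends great circles to lines. It therefore suffices to know the same bound for the Nikodym maximal function of $\R^N$ when $q\geq N$. That bound is a known consequence of Theorem \ref{LS}; see \cite{Tao}.

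For the converse, use the construction of Section \ref{comp} with $t_0<r_0/8$, and let $f=1_U$ with $U$ as in Proposition \ref{tubes}. Then $f^*_\eta\gtrsim\tau$ at the points $(t,X(t,a))$ with $|a|\le\rho$ and $|t-t_0|\le c$. These points fill a set of measure $\sim\rho^{n-1}$, because $Y(t)$ is invertible there. The assumed bound gives $\tau^q\lesssim\eta^{-q\eps}\tau^{n+\kappa(M)}$ with $\tau=\eta^{1/6}$. Hence $q\geq n+\kappa(M)\geq N$.
\end{proof}

\subsection{A gap theorem}

\begin{corollary}
Let $M$ be a closed manifold of dimension $n\geq3$. If $\alpha_*(M)>\frac1{2(n+1)}$, then $M$ has constant sectional curvature. The threshold cannot be lowered in any even dimension $n\geq4$.
\end{corollary}

\begin{proof}
Theorem \ref{nec} gives $\kappa(M)=0$. Thus every vector of $v^\perp$ is an eigenvector of $R_v$, and each $R_v$ is scalar. Two tangent planes that share a line therefore have the same curvature. Any two planes at a point share a line with a common third plane, so the curvature is pointwise constant. It is constant by Schur's theorem. The last assertion is Theorem \ref{main} for $\CP^{n/2}$.
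\end{proof}

\section{Reductions}\label{red}

If $\beta\in C_c^\infty(\R)$, then $\beta(\lambda^{-2}P^2)$ is a semiclassical pseudodifferential operator on any closed manifold \cite[Proposition 2.1]{BGT1}. We use the following standard consequences. For $1<p<\infty$, $s\geq0$, $\lambda\geq1$ and $F_\lambda=\beta(\lambda^{-2}P^2)F$,
\begin{equation}\label{LP}
\begin{gathered}
\|F_\lambda\|_{p,\lambda}\lesssim\|F\|_p,\qquad\|F_\lambda\|_{L^p_s}\lesssim\lambda^s\|F\|_p,\\
\|F_\lambda\|_{p,\lambda}\lesssim\lambda^{-s}\|F\|_{L^p_s}\quad\text{if }0\notin\operatorname{supp}\beta .
\end{gathered}
\end{equation}
In \eqref{BR} the values $\lambda<1$ involve finitely many eigenspaces and can be ignored. Since $S^\delta_\lambda$ is self-adjoint, we may also assume $p\geq2$.

\subsection{The Hopf lift}
Let $M$ be a projective space. The Hopf map $\pi:S^N\to M$ is a Riemannian submersion from the unit sphere, and its fibers are great spheres of dimension $N-n$; see \cite[Chapter 3]{Be}.

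\begin{lemma}\label{lift}
For every function $h$ of at most polynomial growth and every $f\in C^\infty(M)$,
\[
h(P_{S^N})(f\circ\pi)=\big(h(P_M)f\big)\circ\pi,\qquad\|f\circ\pi\|_{L^p(S^N)}=|S^{N-n}|^{1/p}\|f\|_{L^p(M)}.
\]
The distinct eigenvalues of $P_M$ are $1$-separated.
\end{lemma}

\begin{proof}
The fibers are totally geodesic, so $\Delta_{S^N}(f\circ\pi)=(\Delta_Mf)\circ\pi$. Eigenfunctions thus lift to eigenfunctions with the same eigenvalue, which gives the first identity. The second is the coarea formula. Finally, the eigenvalues of $P_M$ are among the numbers $\sqrt{j(j+N-1)}$, $j=0,1,\dots$, and these are $1$-separated.
\end{proof}

\subsection{Spectral windows of unit length}

\begin{lemma}\label{sub}
Let $M$ be a closed manifold on which \eqref{BR} holds. Then for every Schwartz function $\chi$ and all $\lambda\geq1$,
\[
\|\chi(P-\lambda)\|_{L^p\to L^p}\lesssim\lambda^\delta .
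\]
\end{lemma}

\begin{proof}
Let $\phi$ be smooth and supported in $[-3,3]$. Weyl's fractional integration formula reads
\[
\phi(u)=\int(s-u)_+^\delta\,\phi_\delta(s)\,ds ,
\]
where $\phi_\delta$ is a constant multiple of the Weyl derivative of $\phi$ of order $\delta+1$. It is supported in $(-\infty,3]$, and $|\phi_\delta(s)|\lesssim\|\phi\|_{C^L}(1+|s|)^{-\delta-2}$ for some $L=L(\delta)$. For $\mu\geq2$, substitute $u=(P^2-\mu^2)/\mu$. This gives
\[
\phi\Big(\frac{P^2-\mu^2}{\mu}\Big)=\int_{-\mu}^{3}(\mu+s)^\delta\,S^\delta_{\sqrt{\mu^2+\mu s}}\;\phi_\delta(s)\,ds ,
\]
an operator of norm $\lesssim\mu^\delta\|\phi\|_{C^L}$.

If $\chi_0$ is supported in $[-1,1]$, take $\phi(u)=\chi_0(\sqrt{\mu^2+\mu u}-\mu)$. Then $\|\phi\|_{C^L}\lesssim\|\chi_0\|_{C^L}$ uniformly in $\mu\geq2$, and so
\[
\|\chi_0(P-\mu)\|_{L^p\to L^p}\lesssim\mu^\delta\|\chi_0\|_{C^L}.
\]
A Schwartz function can be written as $\chi=\sum_{j\in\mathbb Z}\chi_j(\cdot-j)$, where the $\chi_j$ are supported in $[-1,1]$ and have rapidly decreasing $C^L$ norms. Apply the last bound with $\mu=\lambda+j$ whenever $\lambda+j\geq2$. The remaining terms involve only the eigenspaces with eigenvalue at most $3$, and contribute $O(1)$.
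\end{proof}

\section{Straightening the geodesics}\label{str}

In this section we work on $S^N$, with $N$ as in \eqref{N}. Since $N$ is odd, $b:=(N-1)/2$ is an integer. The operator
\begin{equation}\label{A}
A:=\sqrt{-\Delta_{S^N}+b^2}
\end{equation}
acts on spherical harmonics of degree $j$ as multiplication by $j+b$.

\begin{proposition}\label{wave}
Let $2\le p\le\frac{2N}{N-1}$ and $0<\eps<1$. If $\lambda\geq1$ and $r\geq\lambda^{-1}$, then for $F\in C^\infty(S^N)$,
\begin{equation}\label{sphere}
\|\cos(TA)F\|_{L^p(S^N\times[-r,r])}\lesssim r^{1/p}(r\lambda)^\eps\|F\|_{p,\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the flat estimate.} Let $0<s\le r$. By rescaling Theorem \ref{LS} and using the interpolation inequality for Sobolev norms,
\begin{align*}
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^N\times[s,2s])}
&\lesssim s^{1/p}\|(1-s^2\Delta)^{\eps/2}f\|_p\\
&\lesssim s^{1/p}\|f\|_p^{1-\eps}\big(\|f\|_p+s\|\nabla f\|_p\big)^\eps
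\lesssim s^{1/p}(r\lambda)^\eps\|f\|_{p,\lambda}.
\end{align*}
Complex conjugation gives the same bound for $e^{-it\sqrt{-\Delta}}$. Summing over $s=2^{-j}r$, $j\geq0$, we obtain
\begin{equation}\label{flat}
\|\cos(t\sqrt{-\Delta})f\|_{L^p(\R^N\times[-2r,2r])}\lesssim r^{1/p}(r\lambda)^\eps\|f\|_{p,\lambda}.
\end{equation}

\emph{Step 2: the change of variables.} Write $z=(z_0,z')\in S^N\subset\R\times\R^N$, and put $\Omega:=\cos T+z_0$. Consider Penrose's map
\begin{equation}\label{penrose}
(T,z)\longmapsto(t,x):=\Big(\frac{\sin T}{\Omega},\frac{z'}{\Omega}\Big).
\end{equation}
It is a diffeomorphism from $\{|T|<\pi,\ \Omega>0\}$ onto $\R^{1+N}$, and
\[
-dt^2+|dx|^2=\Omega^{-2}(-dT^2+g_{S^N}).
\]
It sends great circles traversed at unit speed to straight light rays, and it plays the role of the projective change of variables in \cite{GLW}. By the conformal covariance of the wave operator \cite[Appendix A.4]{Ho}, if $W$ solves $(\partial_T^2+A^2)W=0$, then $u(t,x):=\Omega^bW(T,z)$ solves $(\partial_t^2-\Delta)u=0$.

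Take $W=\cos(TA)F$. Then $u$ is smooth and even in $t$, so $\partial_tu(0,\cdot)=0$. On the compact set
\[
\mathcal K:=\{|T|\le\pi/2,\ z_0\geq1/\sqrt2\}
\]
we have $1/\sqrt2\le\Omega\le2$. Hence the Jacobian of \eqref{penrose} is comparable to $1$ there, $|t|\le2|T|$, and $|t|+|x|\le3$.

Let $\zeta\in C_c^\infty(\R^N)$ equal $1$ on $\{|x|\le4\}$, and put $f=\zeta\,u(0,\cdot)$. By finite propagation speed, $u=\cos(t\sqrt{-\Delta})f$ on the image of $\mathcal K$. At $T=0$ the map \eqref{penrose} is the stereographic projection, so $\|f\|_{p,\lambda}\lesssim\|F\|_{p,\lambda}$. For $r\le\pi/2$, \eqref{flat} now gives \eqref{sphere} with $S^N$ replaced by the cap $\{z_0\geq1/\sqrt2\}$. Finitely many rotations of this cap cover the sphere, so \eqref{sphere} holds for $r\le\pi/2$.

\emph{Step 3: long times.} A spherical harmonic of degree $j$ has parity $(-1)^j$. Therefore
\[
W(T+\pi,z)=(-1)^bW(T,-z),
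\]
and $\|W(T,\cdot)\|_p$ is $\pi$-periodic in $T$. For $r>\pi/2$, cover $[-r,r]$ by $O(r)$ intervals of length $\pi$ and apply the case $r=\pi/2$ to each.
\end{proof}

{\bf\noindent Proof of the sufficiency in Theorem \ref{main}.}
Let $2\le p\le\frac{2N}{N-1}$, $\delta>0$ and $\lambda\geq1$. By Lemma \ref{lift}, it is enough to bound $S_\lambda^\delta$ on $L^p(S^N)$. For $s\geq0$ write
\[
(1-s)_+^\delta=\beta_0(s)+\sum_{j\geq2}2^{-j\delta}\psi\big(2^j(1-s)\big),
\]
with $\beta_0\in C_c^\infty(\R)$ and $\psi\in C_c^\infty((1/2,2))$. Then
\[
S^\delta_\lambda=\beta_0(\lambda^{-2}P^2)+\sum_{j\geq2}2^{-j\delta}h_j(A),\qquad
h_j(\mu):=\psi\Big(2^j\Big(1-\frac{\mu^2-b^2}{\lambda^2}\Big)\Big).
\]
The first term is bounded by \eqref{LP}.

Put $w=2^{-j}\lambda$. The function $h_j$ is even. It is supported in two intervals of length $O(w)$ on which $|\mu|\sim\lambda$, and $|h_j^{(l)}|\lesssim_lw^{-l}$. Hence
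\[
|\widehat{h_j}(T)|\lesssim w(1+w|T|)^{-2}.
\]
Let $\beta\in C_c^\infty(\R)$ equal $1$ on $[0,1]$, and put $F_\lambda=\beta(\lambda^{-2}P^2)F$. Then
\[
h_j(A)F=\frac1{2\pi}\int\widehat{h_j}(T)\cos(TA)F_\lambda\,dT .
\]
Split the integral at the points $|T|=r_l:=2^l/w$, $l\geq0$, and note that $r_l\lambda=2^{l+j}\geq1$. H\"older's inequality, Proposition \ref{wave} and \eqref{LP} give
\[
\|h_j(A)F\|_p\lesssim\sum_{l\geq0}4^{-l}w\cdot r_l^{1-1/p}\cdot r_l^{1/p}2^{(l+j)\eps}\|F_\lambda\|_{p,\lambda}\lesssim2^{j\eps}\|F\|_p .
\]
Choosing $\eps<\min\{\delta,1\}$ and summing in $j$ completes the proof. \qed

\section{Compression of geodesic tubes}\label{comp}

We begin with the invariant $\kappa$ of a projective space.

\begin{lemma}\label{kappa}
If $M$ is a projective space, then $\kappa(M)\geq N-n$.
\end{lemma}

\begin{proof}
Put $k=N-n$, so that $k=1$ or $k=3$. The Jacobi operator has the eigenvalue $4$ with multiplicity $k$, and the eigenvalue $1$ with multiplicity $(k+1)(m-1)\geq k$; see \cite[Chapter 3]{Be}. Choose orthonormal eigenvectors $e_1,\dots,e_k$ for the eigenvalue $4$ and $e_1',\dots,e_k'$ for the eigenvalue $1$. Let $E$ be spanned by the vectors $e_i+e_i'$. Then $E+R_vE$ contains all the $e_i$ and $e_i'$, so it has dimension $2k$.
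\end{proof}

On the Cayley plane the two multiplicities are $7$ and $8$, so the same proof gives $\kappa\geq7$.

From now on $M$ is any closed manifold and $\kappa=\kappa(M)$. Choose $v$ and $E$ as in the definition of $\kappa$, and write $R=R_v$. Let $\gamma$ be the geodesic with $\gamma'(0)=v$, and let $(t,y)\in\R\times\R^{n-1}$ be Fermi coordinates along a short piece of $\gamma$. The map $R$ is injective on $E$, and $E\cap RE=\{0\}$. We can therefore split
\[
\R^{n-1}=v^\perp=E\oplus E'\oplus RE,\qquad\dim E'=n-1-2\kappa .
\]
We denote the components of $y$ by $y_E$, $y_{E'}$ and $y_{RE}$. Our parameter space is
\[
V:=E\times(E\oplus E'),\qquad\dim V=n-1 .
\]

For small $a=(a_0,a_1)\in V$, let $\gamma_a$ be the geodesic given by a graph $y=X(t,a)$ with $X(0,a)=a_0$ and $\partial_tX(0,a)=a_1$. The function $X$ is smooth and $X(t,0)=0$. Hence
\begin{equation}\label{lin}
X(t,a)=Y(t)a+O(|a|^2),
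\end{equation}
where $J(t)=Y(t)a$ is the normal Jacobi field with $J(0)=a_0$ and $J'(0)=a_1$. In the parallel frame it solves $J''+R(t)J=0$, with $R(0)=R$. Taylor's formula gives
\begin{equation}\label{taylor}
J(t)=a_0+ta_1-\frac{t^2}2Ra_0-\frac{t^3}6\big(Ra_1+R'(0)a_0\big)+O(t^4|a|).
\end{equation}

The next lemma shows that these geodesics are compressed near $t=0$, but spread out at later times.

\begin{lemma}\label{jacobi}
For $|t|$ small, $J=Y(t)a$ satisfies
\begin{equation}\label{three}
|J_E|\lesssim|a|,\qquad|J_{E'}|\lesssim|t||a|,\qquad\Big|J_{RE}+\frac{t^2}2RJ_E\Big|\lesssim|t|^3|a| .
\end{equation}
Moreover, $Y(t):V\to\R^{n-1}$ is invertible for all sufficiently small $t>0$.
\end{lemma}

\begin{proof}
We have $a_0\in E$, $a_1\in E\oplus E'$ and $Ra_0\in RE$. So \eqref{taylor} gives
\[
J_E=a_0+O(|t||a|),\qquad J_{E'}=O(|t||a|),\qquad J_{RE}=-\frac{t^2}2Ra_0+O(|t|^3|a|),
\]
and \eqref{three} follows.

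Now suppose that $J(t)=0$ for a small $t>0$. By \eqref{taylor}, $a_0=-ta_1+O(t^2|a_0|+t^3|a|)$. It follows that
\[
a_0=-ta_1+O(t^3|a_1|).
\]
Inserting this into the terms of order two and three in \eqref{taylor}, we find
\begin{equation}\label{zero}
a_0+ta_1+\frac{t^3}3Ra_1=O(t^4|a_1|).
\end{equation}
Write $a_1=e+e'$ with $e\in E$ and $e'\in E'$. The $E'$-component of \eqref{zero} gives $e'=O(t^2|a_1|)$, and so $Ra_1=Re+O(t^2|a_1|)$. The $RE$-component of \eqref{zero} then gives $Re=O(t|a_1|)$. Since $R$ is injective on $E$, we conclude that $|a_1|\lesssim t|a_1|$. For small $t$ this forces $a_1=0$, and then $a_0=0$.
\end{proof}

Fix $t_0\in(0,1/2)$ so small that $Y(t_0)$ is invertible, the Fermi coordinates are defined for $|t|\le2t_0$, and $4t_0$ is less than the injectivity radius. Let $c\in(0,t_0/4)$ be a small constant such that $Y(t)$ is invertible for $|t-t_0|\le c$. We shall decrease $c$ once more in Section \ref{fin}.

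For small $\eta>0$ put
\begin{equation}\label{scales}
\rho:=\eta^{1/2},\qquad\tau:=\eta^{1/6},\qquad\text{so that}\qquad\rho^2=\rho\tau^3=\eta .
\end{equation}
For $|a|\le\rho$, define two pieces of the tube around $\gamma_a$:
\begin{align*}
T_a&:=\{(t,y):|t-t_0|\le c,\ |y-X(t,a)|\le c\eta\},\\
T_a^*&:=\{(t,y):|t|\le\tau,\ |y-X(t,a)|\le c\eta\}.
\end{align*}
Let $\mathcal A$ be a maximal $\eta$-separated subset of $\{a\in V:|a|\le\rho\}$. Thus $\#\mathcal A\sim(\rho/\eta)^{n-1}$.

\begin{proposition}\label{tubes}
The tubes $T_a$, $a\in\mathcal A$, have bounded overlap. The set $U:=\bigcup_{|a|\le\rho}T_a^*$ satisfies
\[
|U|\lesssim\tau^{n+\kappa}\rho^{n-1}.
\]
\end{proposition}

\begin{proof}
By \eqref{lin} and \eqref{scales}, every point $(t,y)$ of $T_a$ or $T_a^*$ satisfies $y=Y(t)a+O(\eta)$. If $T_a$ meets $T_{a'}$, then $Y(t)(a-a')=O(\eta)$ for some $t$ with $|t-t_0|\le c$. Hence $|a-a'|\lesssim\eta$, which gives the bounded overlap.

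If $(t,y)\in U$, then \eqref{three} and \eqref{scales} give
\[
|y_E|\lesssim\rho,\qquad|y_{E'}|\lesssim\rho\tau,\qquad\Big|y_{RE}+\frac{t^2}2Ry_E\Big|\lesssim\rho\tau^3 .
\]
By Fubini's theorem, each slice of $U$ with $t$ fixed has measure
\[
\lesssim\rho^\kappa\,(\rho\tau)^{n-1-2\kappa}\,(\rho\tau^3)^\kappa=\rho^{n-1}\tau^{n-1+\kappa}.
\]
It remains to integrate over $|t|\le\tau$.
\end{proof}

\section{Going from tubes to Riesz means}\label{fin}

Choose a Schwartz function $\chi$ with $\widehat\chi\in C_c^\infty((t_0/2,2t_0))$ and $\widehat\chi(t_0)\neq0$. We use the standard description of $\chi(P-\lambda)$ given by the Hadamard parametrix; see \cite[Lemma 5.1.3]{Sbook} and \cite[Theorem 4]{BGT2}. For $\dist(x,x')$ in a neighborhood of $t_0$ and $\lambda\geq1$, its kernel is
\begin{equation}\label{kernel}
\lambda^{\frac{n-1}2}e^{-i\lambda\dist(x,x')}\big(B(x,x')+O(\lambda^{-1})\big),
\end{equation}
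where $B$ is smooth, independent of $\lambda$, and nonzero when $\dist(x,x')=t_0$.

\begin{proposition}\label{lower}
Let $1<p<\infty$. For all large $\lambda$,
\[
\|\chi(P-\lambda)\|_{L^p\to L^p}\gtrsim\lambda^{\frac1{12}\left((n+\kappa)\alpha(p)-\frac12\right)} .
\]
\end{proposition}

\begin{proof}
The kernel of $\chi(P-\lambda)$ is symmetric, so we may assume $p\geq2$. Take $\eta=\lambda^{-1/2}$, so that $\tau=\lambda^{-1/12}$.

For a point $x$ near $\gamma_a$, let $s_a(x)$ be the arclength coordinate of the nearest point of $\gamma_a$, increasing with $t$. Let $x\in T_a^*$ and $x'\in T_a$. Both points lie within $O(c\eta)$ of $\gamma_a$, and their distance is comparable to $t_0$. At the two nearest points, the gradients of the distance function are tangent to $\gamma_a$. The first order terms in its Taylor expansion therefore vanish, and
\begin{equation}\label{phase}
\dist(x,x')=s_a(x')-s_a(x)+O(c^2\eta^2).
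\end{equation}
Also, for large $\lambda$,
\[
B(x,x')=B(\gamma(0),\gamma(t_0))+O(c).
\]
The constants in these two formulas do not depend on $c$.

Put $f_a:=e^{i\lambda s_a}1_{T_a}$. Since $\lambda\eta^2=1$, formulas \eqref{kernel} and \eqref{phase} show that there is no cancellation in $\chi(P-\lambda)f_a(x)$ once $c$ is small enough. Fixing such a $c$, we get
\begin{equation}\label{beam}
|\chi(P-\lambda)f_a(x)|\gtrsim\lambda^{\frac{n-1}2}|T_a|\gtrsim1\qquad\text{for }x\in T_a^* .
\end{equation}

Apply $\chi(P-\lambda)$ to $\sum_{a\in\mathcal A}\pm f_a$ with independent random signs. Khintchine's inequality and \eqref{beam} yield
\begin{equation}\label{khin}
\Big\|\sum_{a\in\mathcal A}1_{T_a^*}\Big\|_{p/2}\lesssim\|\chi(P-\lambda)\|_{L^p\to L^p}^2\Big\|\sum_{a\in\mathcal A}1_{T_a}\Big\|_{p/2}.
\end{equation}
By the bounded overlap in Proposition \ref{tubes}, the last norm is $\lesssim\rho^{2(n-1)/p}$. On the left, the function is supported in $U$ and has integral $\sim\tau\rho^{n-1}$. As $1-\frac2p=2\alpha(p)$, H\"older's inequality and Proposition \ref{tubes} give
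\[
\Big\|\sum_{a\in\mathcal A}1_{T_a^*}\Big\|_{p/2}\gtrsim\tau\rho^{n-1}|U|^{-2\alpha(p)}\gtrsim\tau^{1-2(n+\kappa)\alpha(p)}\rho^{2(n-1)/p}.
\]
Thus \eqref{khin} implies $\|\chi(P-\lambda)\|_{L^p\to L^p}\gtrsim\tau^{\frac12-(n+\kappa)\alpha(p)}$, which is the claim.
\end{proof}

{\bf\noindent Proof of Theorem \ref{nec}.}
For $1<p<\infty$, compare Lemma \ref{sub} with Proposition \ref{lower} and let $\lambda\to\infty$. If \eqref{BR} holds for $p=1$ or $p=\infty$, then by duality and interpolation it holds with the same $\delta$ for all $1<p<\infty$. The required inequality follows by letting $p\to\infty$. \qed

\medskip
{\bf\noindent Proof of the necessity in Theorem \ref{main}.}
By Lemma \ref{kappa}, $n+\kappa(M)\geq N$. If $\alpha(p)>\frac1{2N}$, Theorem \ref{nec} shows that \eqref{BR} fails for every $\delta$ with
\[
0<\delta<\frac1{12}\Big(N\alpha(p)-\frac12\Big).
\]
Together with Section \ref{str}, this completes the proof of Theorem \ref{main}. \qed

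\end{document}
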